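# Higher cocycle superrigidity for Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a lattice in a simple group of rank $r\ge2$ over a local field of characteristic zero. We prove that, in every degree below $r$, the cohomology of a Bernoulli shift of Γ equals the cohomology of Γ. This answers a question of Popa for these groups below the rank, and the bound on the degree is sharp. For example, the Bernoulli orbit relation of $\mathrm{SL}_m(\mathbb Z)$, $m\geq5$, has $H^2(\mathcal R,\mathbb T)=\mathbb Z/2$. The main step is a cosystolic inequality below the rank.

## 1. The problem and the results

Let a countable group Γ act on a standard probability space $X$, preserving the measure (a p.m.p. action). For a Polish abelian group $A$, let $L^0(X,A)$ be the module of measurable maps $X\to A$, with convergence in measure. If the action is free, $H^n(\Gamma,L^0(X,A))$ is the Feldman–Moore cohomology $H^n(\mathcal R,A)$ of the orbit relation [FM]. The group $H^2(\mathcal R,\mathbb T)$, where $\mathbb T=\mathbb R/\mathbb Z$, parametrizes the Cartan inclusions over $\mathcal R$. The constant functions give a map
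$$\theta^n:H^n(\Gamma,A)\longrightarrow H^n(\Gamma,L^0(X,A)).$$

**Previous results.** For Bernoulli shifts of infinite Kazhdan groups and $A=\mathbb T$, Popa and Sasyk [PS] proved that $\theta^1$ is an isomorphism. Popa's cocycle superrigidity theorems [P1, P2] extend this to many other targets and to product groups.

Popa asked whether $\theta^n$ is also an isomorphism for $n\ge2$ [P1, §6.6]. Jiang [J] showed that $\theta^2$ is injective for Kazhdan groups, and that it is not surjective for some of cohomological dimension two. He recorded the computation of $H^2$ for Bernoulli shifts of Kazhdan groups as open. To my knowledge, $H^2(\mathcal R,\mathbb T)$ has not been computed for any free p.m.p. action of an infinite Kazhdan group.

**Conventions.** A *semisimple group* means $G=\mathbf G(K)$, where $K$ is a local field of characteristic zero and $\mathbf G$ is a connected, simply connected, semisimple $K$-group. Its rank is the $K$-rank. It is *simple* if $\mathbf G$ is almost $K$-simple.

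**Theorem A.** *Let Γ be any lattice in a simple group of rank $r\ge2$. Let $X=X_0^I$, where $X_0$ is a standard probability space and $I$ is a countable Γ-set with infinite orbits, for example $I=\Gamma$. Let $A$ be $\mathbb T$, $\mathbb R$ or a countable abelian group. Then $\theta^n$ is an isomorphism for $n<r$ and is injective for $n=r$.*

The known Schur multipliers [Mi, vdK] therefore give, for the orbit relation of any nontrivial Bernoulli shift of $\mathrm{SL}_m(\mathbb Z)$,
$$H^2(\mathcal R,\mathbb T)=(\mathbb Z/2)^2\quad(m=4),\qquad H^2(\mathcal R,\mathbb T)=\mathbb Z/2\quad(m\ge5).$$
Surjectivity can fail for $n=r$, in every rank (Proposition 7.1). Surjectivity of $\theta^2$ for $\mathrm{SL}_3(\mathbb Z)$, also asked about in [J], is not decided here.

Theorem A comes from a result about arbitrary ergodic actions, whose degree-one case is a classical consequence of property (T).

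**Theorem B.** *Let Γ be as in Theorem A, and let $A$ be $\mathbb T$ or countable. For every ergodic p.m.p. action of Γ, the cokernel of $\theta^n$ is countable for $n<r$.*

The estimate behind Theorem B also applies to finite actions.

**Theorem C.** *Let Λ be a torsion-free cocompact lattice in a simple group of rank $r\geq2$, with a finite classifying complex $Y$. There are $\eta,C>0$ with the following property. Let $Y'\to Y$ be a connected cover of finite degree $k$, let $A$ be any abelian group, and let $n<r$. Then every cocycle $c\in C^n(Y',A)$ with $|\operatorname{supp}c|\le\eta k$ equals $db$ for some $b$ with $|\operatorname{supp}b|\le C|\operatorname{supp}c|$.*

Such inequalities were known for quotients of buildings with sufficiently large residue field [EK, KM, GT]. Frączyk and Lowe [FL] proved related geometric inequalities in low codimension for octonionic hyperbolic manifolds and split real groups. Theorem C covers all degrees below the rank, for archimedean fields and for every residue field.

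The method also applies to products.

**Theorem D.** *Suppose that a countable group Γ has a normal subgroup $\Gamma_1\times\dots\times\Gamma_r$ with all $\Gamma_i$ nonamenable. Then the conclusion of Theorem A holds for $X=X_0^\Gamma$.*

In particular, $\theta^n$ is an isomorphism in *all* degrees if Γ has a normal subgroup that is an infinite direct sum of nonamenable groups. Examples are $F_2\wr\mathbb Z$ and the Kazhdan wreath-like products of [CIOS] with nonamenable base.

**Method and credit.** The starting point is the idea of Gohla and Thom [GT]. They put a norm on cohomology with coefficients in $L^0(X,A)$, use a cosystolic inequality to keep nonzero classes away from zero, and pass to metric ultraproducts. They use this discreteness to obstruct weak containment. We use it to show that classes cannot move under Popa's malleable deformation.

To prove the inequality we follow the induction over Levi subgroups, through the opposition complex, that Bader, Bader, Bader and Sauer [BBBS] use for linear $L^p$-coefficients. We also use the ultrapower argument of Bader and Sauer [BS]. Our coefficients may be torsion groups, where averaging is impossible. The new ingredient, Lemma 3.3, replaces averaging by a band projection in an ultrapower.

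## 2. Standard tools

### Measurable cohomology

Let $H$ be locally compact and second countable, and let $M$ be a Polish $H$-module. Then $H^n(H,M)$ denotes Moore's cohomology, computed from equivariant Borel maps $H^{n+1}\to M$. For discrete groups it is ordinary cohomology. Facts (B1)–(B3) are from [Mo].

**(B1)** Continuous surjective homomorphisms of Polish groups have Borel sections. Hence an exact sequence $0\to M\to M^0\to M^1\to\cdots$ of Polish modules gives a spectral sequence
$$E_1^{p,q}=H^q(H,M^p)\Rightarrow H^{p+q}(H,M).$$
For a p.m.p. $H$-space Ω, we apply this to
$$0\to M\to L^0(\Omega,M)\to L^0(\Omega^2,M)\to\cdots,\tag{1}$$
with the usual alternating differential. This sequence is exact by Fubini: if $f$ is a cocycle, then $f(\omega,\cdot)$ is a primitive for almost every ω. For normed modules the same holds with $L^2$ in place of $L^0$.

**(B2) Shapiro's lemma.** For a closed subgroup $L\le H$, the $L$-equivariant Borel maps $H^{n+1}\to M$ compute $H^n(L,M)$.

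Let $\Lambda\le H$ be a lattice and $M$ a Polish Λ-module. Let $I^0M$ be the module of classes of measurable maps $F:H\to M$ with $F(g\lambda)=\lambda^{-1}F(g)$. Choose a Borel map $\pi:H\to\Lambda$ with $\pi(\lambda g)=\lambda\pi(g)$. Then
$$\hat c(g_0,\dots,g_n)(g)=c\big(\pi(g^{-1}g_0),\dots,\pi(g^{-1}g_n)\big)\tag{2}$$
induces an isomorphism $H^n(\Lambda,M)\cong H^n(H,I^0M)$. If $M$ is an $H$-module, then $I^0M\cong L^0(H/\Lambda,M)$. For cocompact Λ, we choose π so that $\{g^{-1}\pi(g):g\in H\}$ is relatively compact.

**(B3) Hochschild–Serre.** Let $S$ be closed and normal in $H$, with $H^q(S,M)=0$ for $q<s$. Then $H^q(H,M)=0$ for $q<s$, and restriction $H^s(H,M)\to H^s(S,M)$ is injective. For discrete groups its image is $H^s(S,M)^{H/S}$.

**(B4)** Every class has a representative mapping compact sets to relatively compact sets [AM].

To recall the proof of (B4), a class of degree $n\geq1$ comes by dimension shifting from a class of degree $n-1$ with values in $L^0(H,M)/M$. By induction, choose an inhomogeneous representative of the latter with the stated property. Compact sets in a Polish quotient group lift to compact sets, so this representative has a Borel lift with the same property. Take the coboundary of the lift.

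### Semisimple groups

**(G1)** Every semisimple group has a torsion-free cocompact lattice, by [BH] and Selberg's lemma. Such a lattice has a finite classifying complex.

**(G2)** Write $\prec$ for weak containment of orthogonal or unitary representations. Call a representation *almost tempered* if some tensor power is weakly contained in the regular representation. This property survives restriction to closed subgroups, passage to weakly contained representations, and tensoring with any representation.

An almost tempered representation of a semisimple group has no nonzero vector fixed by a noncompact simple factor, since such factors are nonamenable. By the Howe–Moore theorem, its matrix coefficients vanish at infinity.

If $G$ is simple of rank at least two, then $G$ and its lattices have property (T), and every representation of $G$ without invariant vectors is almost tempered [Co, Oh].

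**(G3)** Let $G$ be semisimple of rank $r\geq1$. Its *opposition complex* Δ has as simplices the ordered pairs $(P,P^-)$ of opposite proper $K$-parabolic subgroups, ordered by reverse inclusion. By von Heydebreck's theorem [vH], Δ is homotopy equivalent to a wedge of $(r-1)$-spheres.

The group $G$ preserves types and has finitely many orbits of simplices. The stabilizer of a $p$-simplex is the Levi subgroup $L=P\cap P^-$. The $K$-points of its algebraic derived group form a closed normal semisimple subgroup of rank $r-1-p$. The centre of $L$ contains an element $z$ with $z^j\to\infty$.

## 3. Decomposable modules

An *$L^2$-space* is a real Banach lattice of the form $L^2(Y)$, for a measure space $Y$. Closed sublattices and ultraproducts of $L^2$-spaces are $L^2$-spaces [LT, Theorem 1.b.2]. Two elements are *disjoint* if $|u|\wedge|v|=0$. The *band* generated by a set is its double disjoint complement. The orthogonal projection onto a band restricts functions to the support of that band.

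Ultraproducts are taken along a fixed nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. They consist of bounded sequences modulo $\mathcal U$-null sequences.

The next definition adapts Kantorovich's decomposable lattice norms to abelian groups.

**Definition 3.1.** A *decomposable module* $(M,E)$ consists of an abelian group $M$, an $L^2$-space $E$, and a map $|\cdot|:M\to E_+$ such that:

1. $|m|=0$ exactly when $m=0$, $|-m|=|m|$, and $|m+m'|\le|m|+|m'|$;
2. $M$ is complete for $\|m\|:=\big\||m|\big\|_2$;
3. if $|m|=u+v$ with $u\wedge v=0$, then $m=m'+m''$ with $|m'|=u$ and $|m''|=v$.

A group acts by automorphisms of $M$ and orthogonal lattice automorphisms of $E$, with $|gm|=g|m|$.

A *linear module* is a real Hilbert space $M=E$ with an orthogonal representation. An *admissible module* is one of these two kinds. For nondiscrete groups, we require $M$ and $E$ to be separable and the actions to be continuous.

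The main example is $M=L^0(X,A)$ and $E=L^2(X)$, with $|m|(x)=|m(x)|$. Here $|a|$ is the distance to $0$ if $A=\mathbb T$, and $|a|=1$ for $a\ne0$ if $A$ is countable.

Let $P$ be a band projection of $E$. By conditions 1 and 3, $M$ is the direct sum of the subgroups $\{m:|m|\in PE\}$ and $\{m:|m|\in(1-P)E\}$. So $P$ induces an **additive** projection of $M$, also written $P$, with $|Pm|=P|m|$. It commutes with every group element that preserves the band.

For $w\in E$, let $P_w$ be restriction to $\{w>0\}$. In condition 3 we have $m'=P_{u-v}m$. If $|w|=|m|$, then for all $w'\in E$ and $m'\in M$,
$$\|P_wm-P_{w'}m'\|\le\|w-w'\|+\|m-m'\|.\tag{3}$$
Indeed, wherever exactly one of $w,w'$ is positive, we have $|m|=|w|\le|w-w'|$.

**Lemma 3.2.** *Each kind of admissible module is preserved by rescaling the norm, by ultraproducts, and, in the separable case, by $(M,E)\mapsto(L^2(\Omega,M),L^2(\Omega,E))$. For a countable acting group, every countable subset of $M$ lies in a separable invariant admissible submodule $(M',E')$ with $E'\subset E$.*

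*Proof.* Only condition 3 needs an argument. Rescaling is immediate. In $L^2(\Omega,M)$, decompose pointwise; the result is measurable by (3).

In an ultraproduct, suppose $|m|=u+v$ with $u\wedge v=0$. Choose representatives $m_j$ and $u_j,v_j\geq0$, and put $P_j=P_{u_j-v_j}$. Both $P_jv_j$ and $(1-P_j)u_j$ are at most $u_j\wedge v_j$, which tends to zero along $\mathcal U$. Thus $m'=[P_jm_j]$ satisfies $|m'|=u$ and $|m-m'|=v$.

For the last assertion, choose a countable invariant subgroup $M_0$ containing the given set, and a countable invariant $\mathbb Q$-vector sublattice $E_0$, such that $|M_0|\subset E_0$ and $P_wM_0\subset M_0$ for all $w\in E_0$. These are obtained by closing up under the listed operations countably many times. Their closures satisfy condition 3 by (3). ∎

Suppose Λ has a finite classifying complex with $a_n$ cells of dimension $n$. We use the cellular cochains $C^n(M)=M^{a_n}$, with the $\ell^2$-sum norm and with $C^{-1}=0$. The differential $d$ is a matrix over $\mathbb Z\Lambda$. It is therefore Lipschitz and commutes with ultraproducts. Put $B^n=dC^{n-1}(M)$.

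**Lemma 3.3 (key lemma).** *Let Λ have a finite classifying complex, and let $s\ge1$. Let $(M,E)$ be an admissible $(\Lambda\times Z)$-module with $E^Z=0$. Suppose that $H^{s-1}(\Lambda,M')=0$ for every admissible Λ-module $(M',E')$ with $E'\prec E|_\Lambda$. Then $H^s(\Lambda,M)^Z=0$.*

*Proof.* **Step 1: $B^s$ is closed.** We claim that there is $C$ with
$$\operatorname{dist}(x,B^{s-1})\le C\|dx\|\qquad(x\in C^{s-1}(M)).$$
Otherwise there are $x_j$ with $\varepsilon_j:=\operatorname{dist}(x_j,B^{s-1})>j\|dx_j\|$. After subtracting coboundaries, we may assume $\|x_j\|\le2\varepsilon_j$.

Let $M'$ be the ultraproduct of the modules $(M,\|\cdot\|/\varepsilon_j)$. It is admissible over $E^{\mathcal U}\prec E$. The cochain $[x_j]$ is a cocycle at distance at least $1$ from all coboundaries. This contradicts the hypothesis and proves the claim.

So every $y\in B^s$ has a primitive of norm at most $2C\|y\|$. Completeness now shows that $B^s$ is closed.

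**Step 2.** Let $f\in C^s(M)$ satisfy $f-zf\in B^s$ for all $z\in Z$. We show that $f\in B^s$.

In the linear case, the element of least norm in the closed convex hull of $Zf$ is $Z$-invariant, hence zero. Since $B^s$ is a closed subspace, $f\in B^s$.

In the decomposable case, let $f_i$ be the coordinates of $f$, and put
$$u=\sum_i|f_i|,\qquad w=\sum_{\lambda\in\Lambda}\alpha_\lambda\,\lambda u,$$
with positive summable weights $\alpha_\lambda$. As before, the closed convex hull of $Zu$ contains $0$. All the numbers $\langle zu,w\rangle$ are nonnegative, so there are $z_j\in Z$ with
$$\|z_ju\wedge w\|^2\le\langle z_ju,w\rangle\longrightarrow0.\tag{4}$$
By Step 1, we can write $f-z_jf=dx_j$ with $\|x_j\|\le4C\|f\|$.

Work in the ultrapower $(M^{\mathcal U},E^{\mathcal U})$. Let $P$ project onto the band generated by the constant sequence $w$. This is also the band generated by $\Lambda u$, so it is Λ-invariant. Hence $P$ commutes with $d$. We have $Pf=f$, and $P[z_jf]=0$ by (4). Therefore
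$$f=d\big(P[x_j]\big).$$
Write $P[x_j]=[x_j']$. Then $dx_j'\to f$ along $\mathcal U$. Since $B^s$ is closed, $f\in B^s$. ∎

## 4. Vanishing below the rank

**Theorem 4.1.** *Let $G$ be semisimple of rank $r$, and let $n<r$.*

*(a) If $(M,E)$ is an admissible $G$-module and $E$ is almost tempered, then $H^n(G,M)=0$.*

*(b) If Λ is a cocompact lattice in $G$, $(M,E)$ is an admissible Λ-module, and $\operatorname{Ind}_\Lambda^GE$ is almost tempered, then $H^n(\Lambda,M)=0$.*

For linear coefficients, vanishing below the rank is known [BS, BBBS]. We include that case because the same proof covers it. We first need a substitute for the transfer map.

**Lemma 4.2.** *Let Λ be a cocompact lattice in a semisimple group $S$, and put $\Omega=S/\Lambda$. Let $M$ be an admissible $S$-module and $s\geq1$. Suppose that $H^q(S,L^2(\Omega^p,M))=0$ for all $q<s$ and $p\ge1$. Then restriction $H^s(S,M)\to H^s(\Lambda,M)$ is injective.*

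*Proof.* By the $L^2$ version of (1), the map $H^s(S,M)\to H^s(S,L^2(\Omega,M))$ is injective. Let $c$ be a homogeneous cocycle as in (B4), and suppose $c|_\Lambda=db$. It suffices to find a primitive of $c$ with values in $L^2(\Omega,M)$.

For $\omega=g\Lambda$, put $\pi_\omega(x)=g\pi(g^{-1}x)$ and define
$$b_\omega(g_0,\dots,g_{s-1})=g\,b\big(\pi(g^{-1}g_0),\dots,\pi(g^{-1}g_{s-1})\big),$$
$$h_\omega(g_0,\dots,g_{s-1})=\sum_{i=0}^{s-1}(-1)^i\,c(g_0,\dots,g_i,\pi_\omega g_i,\dots,\pi_\omega g_{s-1}).$$
These do not depend on the representative $g$. They are Borel and equivariant jointly in ω and the $g_i$. We have $db_\omega=\pi_\omega^*c$, and the prism identity gives $dh_\omega=\pi_\omega^*c-c$. Thus $c=d(b_\omega-h_\omega)$.

Fix the $g_i$. Since $g$ can be chosen in a compact set, the elements $\pi(g^{-1}g_i)$ range over a finite set, and the elements $\pi_\omega g_i$ range over a relatively compact set. Hence $\|b_\omega\|$ and $\|h_\omega\|$ are bounded in ω. So the primitive takes values in $L^2(\Omega,M)$. ∎

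*Proof of Theorem 4.1.* **For each $G$, (a) implies (b).** A cocycle on Λ takes countably many values, so by Lemma 3.2 we may assume that $(M,E)$ is separable. Let $I^2M\subset I^0M$ consist of those $F$ with $\|F(\cdot)\|\in L^2(G/\Lambda)$. It is an admissible $G$-module over $\operatorname{Ind}_\Lambda^GE$.

By cocompactness, the cochain (2) takes values in $I^2M$. So the Shapiro isomorphism factors through $H^n(G,I^2M)$, which vanishes by (a).

We now prove (a) by induction on $r$. The case $r=0$ is empty.

**Step 1: Levi subgroups.** Let $L$ stabilize a $p$-simplex of Δ, and put $s=r-1-p$. We claim that
$$H^q(L,M)=0\qquad(q\le s).\tag{5}$$
Take $z$ as in (G3). By (G2), $E^{\langle z\rangle}=0$, and hence $M^{\langle z\rangle}=0$. This proves (5) if $s=0$.

Suppose $s\ge1$. Let $S\lhd L$ be the semisimple subgroup of rank $s<r$ from (G3). Choose a torsion-free cocompact lattice $\Lambda<S$.

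By induction, the cohomology of $S$ vanishes in degrees below $s$, both for $M$ and for the modules $L^2((S/\Lambda)^k,M)$. So (B3) gives (5) for $q<s$. By (B3) and Lemma 4.2, restriction
$$H^s(L,M)\longrightarrow H^s(\Lambda,M)$$
is injective. It factors through $H^s(\Lambda\times\langle z\rangle,M)$, so its image is fixed by $z$.

Let $(M',E')$ be an admissible Λ-module with $E'\prec E|_\Lambda$. By continuity of induction,
$$\operatorname{Ind}_\Lambda^SE'\prec\operatorname{Ind}_\Lambda^S(E|_\Lambda)=E|_S\otimes L^2(S/\Lambda),$$
which is almost tempered. Part (b) for $S$ gives $H^{s-1}(\Lambda,M')=0$. Lemma 3.3 now gives $H^s(\Lambda,M)^{\langle z\rangle}=0$. This proves (5).

**Step 2: a Borel contraction of Δ.** Let $\Delta_p$ be the space of $p$-simplices, a finite disjoint union of spaces $G/L$. Let $\Delta_{-1}$ be a point. Ordering vertices by type gives continuous equivariant face maps.

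Represent $p$-chains by finite signed lists of simplices. These lists form a σ-compact metrizable space. The relation "$\partial b=a$ as chains" is closed, because for lists of fixed lengths and signs it is a finite union of sets defined by equalities between simplices. The relation is thus σ-compact, so we can choose a filling $b$ as a Borel function of the boundary $a$.

By (G3), every reduced cycle of degree at most $r-2$ is a boundary. Inductively, let $h(\sigma)$ be the chosen filling of $\sigma-h(\partial\sigma)$. This defines Borel maps with
$$\partial h+h\partial=\mathrm{id}\quad\text{in degrees }-1,\dots,r-2.$$
We do not need $h$ to be equivariant.

**Step 3: gluing.** For $p\ge-1$ and $q\geq0$, let $D^{p,q}$ be the group of equivariant Borel maps $G^{q+1}\times\Delta_p\to M$. These groups form a double complex, whose column $p=-1$ computes $H^*(G,M)$.

Setting $g_0=1$ identifies $D^{p,q}$ with the group of all Borel maps $G^q\times\Delta_p\to M$. By Step 2, each row is therefore exact at all positions $p\le r-2$. It follows that, for $n\le r-1$, the group $H^n(G,M)$ injects into the $n$-th total cohomology of $(D^{p,q})_{p\ge0}$.

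By (B2), the $q$-th cohomology of column $p\ge0$ is a finite product of groups $H^q(L,M)$. By (5), it vanishes when $p+q\le r-1$. So the total cohomology vanishes in degrees at most $r-1$, proving (a). ∎

## 5. Small cocycles are coboundaries

Let Λ have a finite classifying complex, and let $\mathcal X$ be a family of p.m.p. Λ-spaces. Write $L_0^2(X)$ for the functions of mean zero. Consider the following condition.

$(*)_r$: *$H^n(\Lambda,M)=0$ for all $n<r$ and all admissible $(M,E)$ with $E\prec\bigoplus_{X\in\mathcal X}L^2_0(X)$.*

This holds when Λ is a torsion-free cocompact lattice in a simple group $G$ of rank $r\ge2$ and $\mathcal X$ consists of all ergodic actions. Indeed, property (T) gives $E^\Lambda=0$. So $\operatorname{Ind}_\Lambda^GE$ has no invariant vectors, and (G2) and Theorem 4.1(b) apply.

Put $Q_A(X)=L^0(X,A)/A$, with the quotient norm. We omit $A$ when it is fixed.

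**Proposition 5.1.** *Assume $(*)_r$. There are $\eta,C>0$ with the following property. Let $X\in\mathcal X$, and let $N$ be either $L^0(X,A)$ with $A$ countable, or $Q_{\mathbb T}(X)$. If $n<r$ and $c\in C^n(N)$ has $\|c\|\le\eta$, then some $b\in C^{n-1}(N)$ satisfies*
$$\|b\|\le C\|c\|,\qquad\|c-db\|\le\tfrac12\|c\|+C\|dc\|.\tag{6}$$
*If moreover $dc=0$, then $c=db$ for some $b$ with $\|b\|\le2C\|c\|$.*

*Proof.* The last assertion follows by iterating (6) and summing a geometric series.

Suppose that no constants work in (6). Choose counterexamples $(X_j,A_j,N_j,c_j)$ for $\eta=1/j$ and $C=j$, and put $\varepsilon_j=\|c_j\|$. Since $b=0$ fails, we have $\varepsilon_j>0$ and $\|dc_j\|<\varepsilon_j/(2j)$. Passing to a subsequence, we may assume that $n$ is fixed, and that the $A_j$ are either all countable or all equal to $\mathbb T$.

Let $N_{\mathcal U}$ be the ultraproduct of the groups $(N_j,\|\cdot\|/\varepsilon_j)$. Then $[c_j]$ is a cocycle with values in $N_{\mathcal U}$. It suffices to prove
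$$H^n(\Lambda,N_{\mathcal U})=0.\tag{7}$$
Indeed, a primitive gives $b_j$ with $\|b_j\|=O(\varepsilon_j)$ and $\|c_j-db_j\|=o(\varepsilon_j)$ along $\mathcal U$. This contradicts the choice of $c_j$.

Let $M$ be the ultraproduct of the modules $(L^0(X_j,A_j),|\cdot|/\varepsilon_j)$. It is decomposable over $E=\prod_{\mathcal U}L^2(X_j)$. Let $\mathbf 1\in E$ be the class of the constant functions $1$. Its orthogonal complement is $E_0=\prod_{\mathcal U}L^2_0(X_j)$, which is weakly contained in $\bigoplus_{X\in\mathcal X}L^2_0(X)$.

Let $E_a$ be the band generated by $\mathbf 1$, and let $E_s\subset E_0$ be the complementary band. Both are invariant, so they give a decomposition $M=M_a\oplus M_s$ of Λ-modules. By $(*)_r$, we have $H^n(\Lambda,M_s)=0$.

*Countable coefficients.* If $m=[m_j]\in M$, then the support of $m_j$ has measure $O(\varepsilon_j^2)\to0$. Hence $|m|\wedge\mathbf 1=0$. So $N_{\mathcal U}=M=M_s$, which proves (7).

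*Circle coefficients.* Define an equivariant homomorphism
$$\phi:E\to M,\qquad\phi([u_j])=[\varepsilon_ju_j\bmod 1].$$
It satisfies $|\phi(u)|\le|u|$. Equality holds if the functions $u_j$ are uniformly bounded, because $\varepsilon_j\to0$. Such elements are dense in $E_a$, so equality holds on all of $E_a$.

Lifting values to $(-\frac12,\frac12]$ shows that every $m\in M$ equals $\phi(u)$ for some $u$ with $|u|=|m|$. Thus φ restricts to an isomorphism $E_a\cong M_a$.

The natural map $M\to N_{\mathcal U}$ is onto. Its kernel consists of the classes of constants of size $O(\varepsilon_j)$, so it equals $\phi(\mathbb R\mathbf 1)$. Therefore
$$N_{\mathcal U}\cong(E_a\cap E_0)\oplus M_s\tag{8}$$
as Λ-modules. The first summand is a linear module to which $(*)_r$ applies. This proves (7). ∎

**Proof of Theorem C.** We may replace $A$ by the countable subgroup generated by the values of $c$. Let $X$ be the fibre of $Y'\to Y$, with uniform measure. Then $C^n(Y',A)=C^n(L^0(X,A))$ and $\|c\|^2=|\operatorname{supp}c|/k$. Apply Proposition 5.1 and rename the constants. ∎

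**Corollary 5.2.** *Assume $(*)_r$, and let $A$ be $\mathbb T$ or countable. Then $H^n(\Lambda,Q_A(X))$ is countable for all $X\in\mathcal X$ and $n<r$.*

*Proof.* For $N$ as in Proposition 5.1, the coboundaries form an open subgroup of the separable group of cocycles. So $H^n(\Lambda,N)$ is countable. This settles $A=\mathbb T$. For countable $A$, use the long exact sequence and the countability of $H^{n+1}(\Lambda,A)$. ∎

**Proof of Theorem B.** Let $G$ be the ambient group. Choose a torsion-free cocompact lattice $\Lambda<G$ and put $\Omega=G/\Lambda$. Let $W=G\times_\Gamma X$ be the induced action, which is an ergodic p.m.p. $G$-space. By Howe–Moore, $W$ and Ω are mixing. So Λ acts ergodically on $\Omega^p\times W$ and on $\Omega^p$, for every $p$.

Apply (1) and (B2) to the $G$-module $Q(W)$. This gives
$$E_1^{p,q}=H^q\big(\Lambda,L^0(\Omega^p,Q(W))\big)\Rightarrow H^{p+q}(G,Q(W)).$$
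Suppose $p+q<r$. If $p=0$, the term $E_1^{p,q}$ is countable by Corollary 5.2. If $p\ge1$, use the exact sequence
$$0\to Q(\Omega^p)\to Q(\Omega^p\times W)\to L^0(\Omega^p,Q(W))\to0.$$
Since $q+1<r$, Corollary 5.2 again shows that $E_1^{p,q}$ is countable.

Hence $H^n(G,Q(W))$ is countable for $n<r$. It follows that
$$H^n(G,A)\to H^n(G,L^0(W,A))\cong H^n(\Gamma,L^0(X,A))$$
has countable cokernel. This map factors through $H^n(G,L^0(G/\Gamma,A))\cong H^n(\Gamma,A)$, and hence through $\theta^n$. ∎

## 6. From countability to superrigidity

The conclusion of Theorem A is equivalent to the vanishing of $H^n(\Gamma,Q_A(X))$ for all $n<r$.

**Proposition 6.1.** *Let Γ be a countable group, $I$ a countable Γ-set, and $A$ a Polish abelian group. Give $X=\mathbb R^I$ the product Gaussian measure. Suppose that, for this action, $\theta^n$ has countable cokernel for all $n<r$. Then $H^n(\Gamma,Q_A(X_0^I))=0$ for all $n<r$ and every standard probability space $X_0$.*

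*Proof.* Write $\mathcal H^q(W)=H^q(\Gamma,L^0(W,A))$. All atomless standard probability spaces are isomorphic, so $X^p\cong X$ as Γ-spaces for every $p\geq1$. We first treat $X$, by induction on the degree.

**Descent.** Let $n\le r$, and suppose that $\theta^q$ is an isomorphism for all $q<n$. The resolution (1) gives
$$E_1^{p,q}=\mathcal H^q(X^{p+1})\Rightarrow H^{p+q}(\Gamma,A).$$
In each row $q<n$, every term is $H^q(\Gamma,A)$, and the differentials are $0,\mathrm{id},0,\mathrm{id},\dots$. So $E_2^{p,q}=0$ for $p>0$ and $q<n$. Consequently $\theta^n$ is injective, and
$$\operatorname{im}\theta^n=\ker\big(p_2^*-p_1^*:\mathcal H^n(X)\to\mathcal H^n(X^2)\big),\tag{9}$$
where $p_1,p_2:X^2\to X$ are the projections.

**Deformation.** Suppose also that $n<r$. The rotations
$$\rho_t(x,y)=(x\cos t+y\sin t,\,-x\sin t+y\cos t)$$
preserve the measure on $X^2$ and commute with Γ. They fix constant cochains, so $\mathbb R$ acts on the countable group $\mathcal H^n(X^2)/\operatorname{im}\theta^n$.

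This action is trivial. To see this, let $c$ be a cocycle in the bar complex, whose terms are Polish groups. The stabilizer of its class is the set of $t$ for which $\rho_t^*c-c$ is a coboundary plus a constant cocycle. This set is analytic, since $t\mapsto\rho_t^*c$ is continuous. It is a subgroup of countable index in $\mathbb R$, so it is nonmeagre. By Pettis' theorem it is open, and therefore equals $\mathbb R$.

Let $\xi\in\mathcal H^n(X)$. Since $p_1\circ\rho_{\pi/2}=p_2$, we get
$$p_2^*\xi-p_1^*\xi=\theta^n(\alpha)\quad\text{for some }\alpha\in H^n(\Gamma,A).$$
Apply the next differential, $\mathcal H^n(X^2)\to\mathcal H^n(X^3)$. The left side maps to zero. The right side maps to $\theta^n(\alpha-\alpha+\alpha)=\theta^n(\alpha)$. Injectivity of $\theta^n$ for $X^3$ gives $\alpha=0$. By (9), ξ lies in the image of $\theta^n$.

By induction, $\theta^n$ is an isomorphism for $n<r$ and is injective for $n=r$. Thus $H^n(\Gamma,Q(X))=0$ for $n<r$.

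**Arbitrary base.** Put $W=X_0^I$. The sequence
$$0\to Q(W)\to Q(W\times X)\to Q(W\times X^2)\to\cdots$$
is exact. Indeed, it is the quotient of the resolution (1) of $L^0(W,A)$ by its exact subcomplex of constants. For $p\ge1$ we have $W\times X^p\cong X$ as Γ-spaces. So (B1) gives $H^n(\Gamma,Q(W))=0$ for $n<r$. ∎

**Proof of Theorem A.** The action on $\mathbb R^I$ is ergodic, because all orbits in $I$ are infinite. For $A=\mathbb T$ or $A$ countable, combine Theorem B with Proposition 6.1. For $A=\mathbb R$, use the exact sequence
$$0\to Q_{\mathbb Z}(X)\to Q_{\mathbb R}(X)\to Q_{\mathbb T}(X)\to0.\qquad∎$$

## 7. Products and sharpness

**Proof of Theorem D.** As above, we may assume that $A$ is $\mathbb T$ or countable. Choose finitely generated free groups $\Phi_i$ and homomorphisms $\Phi_i\to\Gamma_i$ with nonamenable images.

Call a representation of $\Phi_1\times\dots\times\Phi_k$ *gapped* if no factor has almost invariant vectors. This property passes to weakly contained representations. We claim that
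$$H^n(\Phi_1\times\dots\times\Phi_k,M)=0\qquad(n<k)$$
for every admissible $(M,E)$ with $E$ gapped. This is clear for $k=1$. To pass from $k$ to $k+1$, apply Lemma 3.3 with $\Lambda=\Phi_1\times\dots\times\Phi_k$, $Z=\Phi_{k+1}$ and $s=k$, and then apply Hochschild–Serre.

The representation $L^2_0(\mathbb R^\Gamma)$ is weakly contained in the regular representation of Γ, so it is gapped. Thus $(*)_k$ holds for the product of any $k$ of the $\Phi_i$, with $\mathcal X=\{\mathbb R^\Gamma\}$.

Put $Q=Q_A(X_0^\Gamma)$. For $J\subset\{1,\dots,r\}$, Corollary 5.2 and Proposition 6.1, with $I=\Gamma$, give
$$H^n\Big(\prod_{i\in J}H_i,\,Q\Big)=0\qquad(n<|J|)\tag{10}$$
when every $H_i$ equals $\Phi_i$.

We extend (10) to all choices $H_i\in\{\Phi_i,\Gamma_i\}$ by induction on $k=|J|$. Fix $i\in J$, and let $H'$ be the product of the other factors. By induction and (B3), the cohomology of $H'\times H_i$ vanishes below degree $k-1$, and
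$$H^{k-1}(H'\times H_i,Q)=H^{k-1}(H',Q)^{H_i}.$$
Replacing $\Phi_i$ by $\Gamma_i$ can only shrink this group of invariants. So we may replace the factors one at a time.

This proves (10) for $\Gamma_1\times\dots\times\Gamma_r$. That subgroup is normal in Γ, so (B3) gives $H^n(\Gamma,Q)=0$ for $n<r$. ∎

Finally, the range of degrees in Theorems A and D cannot be enlarged in general. For $r=2$ this also follows from [J].

**Proposition 7.1.** *Let Λ be $F_2^r$, or a torsion-free cocompact lattice in a $p$-adic simple group of rank $r\ge2$. For the Bernoulli shift $X=\mathbb R^\Lambda$ and $A=\mathbb T$, the map $\theta^r$ is not surjective.*

*Proof.* The group Λ has a finite classifying complex of dimension $r$ and nonzero Euler characteristic [Se]. We have shown that $(*)_r$ holds for $\{X\}$. Put $Q=Q_{\mathbb T}(X)$.

Suppose that $\theta^r$ is surjective. Since $H^{r+1}(\Lambda,\mathbb T)=0$, we get $H^r(\Lambda,Q)=0$. So $d:C^{r-1}(Q)\to C^r(Q)$ is a continuous surjection of Polish groups, and is therefore open.

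Every sufficiently small $f\in C^r(Q)$ thus has a primitive of norm at most η. Iterating (6) gives a primitive of norm at most $3C\|f\|$. Hence $d$ is also surjective for the ultraproduct $N_{\mathcal U}$ of the groups $(Q,\|\cdot\|/\varepsilon_j)$, for any $\varepsilon_j\to0$.

By (8), $N_{\mathcal U}$ has $L^2_0(X)$ as a direct summand. The Gaussian coordinates span a copy of $\ell^2(\Lambda)$ in $L^2_0(X)$. So $H^r(\Lambda,\ell^2\Lambda)=0$. The lower degrees vanish by $(*)_r$. All $\ell^2$-Betti numbers of Λ are then zero, which contradicts $\chi(\Lambda)\ne0$. ∎
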